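\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\del}{\partial}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vis}{vis}
\DeclareMathOperator{\im}{Im}

\title{Complete minimal submanifolds of hyperbolic space with bounded entropy:\\
uniform rectifiability and BMO domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
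\maketitle

\begin{abstract}
We determine which Ahlfors regular sets at infinity can be followed, at all scales, by a minimal submanifold of hyperbolic space with bounded density ratios. In every dimension and codimension they are exactly the uniformly rectifiable sets. The underlying estimate for the Jones square function holds for all stationary varifolds, is linear in the density ratios, and does not involve the ambient dimension. We also prove that a quasidisc is a BMO domain if and only if the curvature of an area-minimizing surface in $\HH^3$ spanning its boundary satisfies a Carleson condition with respect to harmonic measure. This answers a question of Zinsmeister recorded by Bishop.
\end{abstract}

\section{Introduction}

The renormalized area of a complete minimal surface $Y\subset\HH^3$ with smooth boundary at infinity was shown in \cite{AM1} to equal
\[
-2\pi\chi(Y)-\frac12\int_Y|A|^2\,d\mu ,
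\]
where $A$ is the second fundamental form. The integral here makes sense for any minimal surface, and it measures the regularity of the curve at infinity. Indeed, Bishop \cite{Bi1} proved that the Jordan curves which bound a minimal surface of finite topology and finite total curvature are precisely the Weil--Petersson curves. See \cite{DMSST,Ma} for recent work in this direction.

A Weil--Petersson curve cannot have even one corner. The classes which arise in the study of singular integrals and harmonic measure are much larger, and allow a definite amount of bending at all scales. Among them are the chord-arc curves, the boundaries of the BMO domains of \cite{AZ,BJ} and, in higher dimensions, the uniformly rectifiable sets of David and Semmes \cite{DS1,DS2}. In the questions at the end of \cite{Bi2}, Bishop asks for analogues of his characterizations for the older families of curves. He records in particular Zinsmeister's question of what can be said about the minimal surfaces associated with BMO domains. In this paper we describe all three of these classes by means of minimal submanifolds.

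There are two bodies of work to which this is related. The first is the asymptotic Plateau problem \cite{An}. Its regularity theory \cite{HL,Li,JX} starts from a boundary which is at least $\mathcal C^1$ and derives information about the minimal submanifold. Similarly, Gromov \cite[\S 8]{Gr} bounds the density of a minimal variety by the visual volume of its boundary; this has been refined and applied in \cite{Be,Ng,BK}. We go in the opposite direction, assuming a density bound and no regularity at infinity.

The second is the search for differential equations which detect uniform rectifiability. Bounded harmonic functions do not see sets of codimension two or more, and few criteria are known which work in all codimensions. David and Mayboroda \cite{DM} obtained the first one, using Green functions of degenerate elliptic operators built from the distance to the set. A proof of the Riesz transform criterion in the remaining codimensions appeared very recently \cite{OA}. The equation used here is nonlinear, but it is M\"obius invariant and does not depend on the set.

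\medskip

{\bf Results:} We prove that a $d$-dimensional Ahlfors regular set $E$ is uniformly rectifiable exactly when the vertical cone over $E$ stays within bounded distance of a $(d+1)$-dimensional minimal submanifold with bounded density ratios. One implication follows from an estimate for arbitrary stationary varifolds. This estimate also gives a dimension-free form of the geometric lemma for cycles which satisfy a linking condition. For planar quasicircles we prove that the BMO and chord-arc properties are each equivalent to a Carleson condition on $|A|^2$, the first with respect to harmonic measure and the second with respect to length.

\medskip

{\bf Outline:} In \S2 we derive two flux inequalities. They control the angles between a minimal variety and the geodesics which run to $\infty$ or to a given boundary point. In \S3 these angles are shown to control the flatness of a measure at infinity. The linear algebra in this step is adapted from the best approximation argument of Naber and Valtorta \cite{NV}. The converse is proved in \S4 by filling in the Lipschitz graphs of a corona decomposition. Curves are treated in \S5, and \S6 shows that the hypotheses of the main theorem are needed.

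\medskip

{\bf Further questions:} The submanifold constructed in \S4 is usually disconnected, and it uses one extra ambient dimension. We do not know whether either feature can be avoided. When the surface in \S5 is a disc, one may also ask for a version of the BMO criterion in terms of its own uniformization.

\subsection{Notation and terminology}

We use the upper half-space model of $\HH^{n+1}$, with points $X=(x,y)$, $x>0$, $y\in\RR^n$, and metric $g=x^{-2}|dX|^2$. A point $\xi\in\RR^n$ is identified with $(0,\xi)$. We write $B(\xi,r)\subset\RR^n$ for a Euclidean ball, $B^+(\xi,r)$ for the half-ball over it, and $\calB_R(p)$ for a hyperbolic ball. The integer $d$ satisfies $1\le d<n$, and
\[
v(R)=|S^d|\int_0^R\sinh^ds\,ds
\]
is the volume of a ball of radius $R$ in $\HH^{d+1}$.

A varifold $V$ is a Radon measure on the bundle of $(d+1)$-planes $P$ tangent to $\HH^{n+1}$, and $\|V\|$ is its mass measure. It is stationary if $\int\dv_PZ\,dV=0$ for all compactly supported $\mathcal C^1$ vector fields $Z$. Minimal submanifolds and area-minimizing currents, with their hyperbolic area, are examples. For these, the monotonicity formula \cite{An} states that $\|V\|(\calB_R(p))/v(R)$ is nondecreasing in $R$, and is at least $1$ if $p$ is in the support. We refer to \cite{Si} for the basic theory. Projections onto $P$ and its complement are denoted by $\top$ and $\perp$.

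A closed set $E\subset\RR^n$ is \emph{$d$-regular} if $\calH^d(E\cap B(\xi,r))\simeq r^d$ for $\xi\in E$ and $0<r<\diam E$. It is \emph{uniformly rectifiable} if, in addition, a fixed proportion of each such $E\cap B(\xi,r)$ is covered by the image of a ball of radius $r$ in $\RR^d$ under a map with a fixed Lipschitz constant. For a measure $\nu$ on $\RR^n$, let
\[
\beta_\nu(\xi,r)^2=\inf_L\ r^{-d-2}\int_{B(\xi,r)}\dist(\zeta,L)^2\,d\nu(\zeta),
\]
the infimum being over affine $d$-planes $L$.

\subsection{Results}

\begin{definition}
The entropy of a varifold $V$ is
\[
\lambda(V)=\sup_{p,\,R}\ \frac{\|V\|(\calB_R(p))}{v(R)} .
\]
The cone over $E\subset\RR^n$ is $\widehat E=\{(r,\xi):\xi\in E,\ 0<r<\diam E\}$.
\end{definition}

We take the name from \cite{Be}, where the density at infinity of a minimal submanifold is related to a hyperbolic version of the Colding--Minicozzi entropy. Below, $\RR^n$ is regarded as a subspace of $\RR^N$ when $N\ge n$.

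\begin{theorem}\label{main}
For a $d$-regular set $E\subset\RR^n$, the following are equivalent.
\begin{enumerate}
\item[a)] $E$ is uniformly rectifiable.
\item[b)] There is a smooth, complete, properly immersed minimal submanifold $Y^{d+1}\subset\HH^{n+2}$, possibly disconnected, with finite entropy and bounded second fundamental form, such that $\sup_{p\in\widehat E}\dist(p,Y)<\infty$.
\item[c)] For some $N\ge n$ and $K\ge1$, there is a stationary $(d+1)$-varifold $V$ in $\HH^{N+1}$ with finite entropy such that $\inf_{p\in\widehat E}\|V\|(\calB_K(p))>0$.
\end{enumerate}
\end{theorem}

That b) implies c) is immediate from the monotonicity formula. That c) implies a) is a consequence of the next result, in which $V$ need not be rectifiable.

\begin{theorem}\label{estimate}
There is a constant $C$, depending only on $d$, with the following property. Let $V$ be a stationary $(d+1)$-varifold in $\HH^{n+1}$ with finite entropy, and let $\nu$ be a measure on $\RR^n$ with $\nu(B(\xi,r))\le r^d$ for all balls. Then for every $K\ge1$ and every ball $B(\xi_0,R)$,
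\[
\int_{B(\xi_0,R)}\int_0^R\|V\|\big(\calB_K((r,\xi))\big)\,\beta_\nu(\xi,r)^2\,\frac{dr}r\,d\nu(\xi)\le e^{CK}\lambda(V)R^d .
\]
\end{theorem}

Here is an application whose statement is purely Euclidean.

\begin{corollary}\label{link}
Let $T$ be a compactly supported integral $d$-cycle in $\RR^n$ with $\|T\|(B(\xi,r))\le\Lambda r^d$ for all balls, let $\nu$ be as above, and let $0<c\le1/2$. Let $G$ be a Borel set of pairs $(\xi,r)$, for each of which there is a round $(n-d-1)$-sphere of radius $r$, centered in $B(\xi,r)$, which has distance at least $cr$ from $\spt T$ and nonzero linking number with $T$. Then
\[
\int_{B(\xi_0,R)}\int_0^R{\bf 1}_G\,\beta_\nu(\xi,r)^2\,\frac{dr}r\,d\nu(\xi)\le c^{-C}\Lambda R^d,\qquad C=C(d).
\]
\end{corollary}

For regular sets which satisfy a linking condition at every scale, uniform rectifiability goes back to Semmes \cite{Sem} and David \cite{Da}. The corollary requires no lower regularity, and its constant is polynomial in $1/c$ and independent of $n$.

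We turn to curves. Let $\Gamma\subset\CC$ be a quasicircle, normalized to pass through $\infty$, and let $\Omega$, $\Omega^*$ be its complementary domains. Let $f$ map the upper half-plane conformally onto $\Omega$, with $f(\infty)=\infty$. The image $\omega$ of Lebesgue measure on $\RR$ under $f$ is harmonic measure with pole at $\infty$. One calls $\Omega$ a \emph{BMO domain} if $\log f'\in\mathrm{BMOA}$, that is, if $|f''/f'|^2\im z\,|dz|^2$ is a Carleson measure. One calls $\Gamma$ \emph{chord-arc} if the length of each subarc is at most a constant times the distance between its endpoints. Chord-arc curves bound BMO domains, but the boundary of a BMO domain need not be rectifiable.

\begin{definition}
An area-minimizing surface spanning $\Gamma$ is the boundary $Y=\del W$ of a locally perimeter-minimizing open set $W\subset\HH^3$ which contains the half-ball over every disc in $\Omega$ and misses the half-ball over every disc in $\Omega^*$.
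\end{definition}

Such surfaces exist and are smooth \cite{An,HL}. We do not assume uniqueness or finite genus.

\begin{theorem}\label{curves}
Let $Y$ be any area-minimizing surface spanning $\Gamma$.
\begin{enumerate}
\item[i)] $\Omega$ is a BMO domain if and only if, for some $C$ and all $\xi\in\Gamma$, $r>0$,
\begin{equation}\label{carlomega}
\int_{Y\cap B^+(\xi,r)}|A|^2\,\omega(B(y,2x))\,d\mu(x,y)\le C\,\omega(B(\xi,r)).
\end{equation}
\item[ii)] $\Gamma$ is chord-arc if and only if $\lambda(Y)<\infty$, and this holds if and only if, for some $C$ and all $\xi\in\Gamma$, $r>0$,
\begin{equation}\label{carllength}
\int_{Y\cap B^+(\xi,r)}|A|^2\,x\,d\mu\le Cr.
\end{equation}
\end{enumerate}
\end{theorem}

\section{Some flux lemmas}

In this section and the next, $V$ is a stationary varifold in $\HH^{n+1}$ with $\lambda=\lambda(V)<\infty$, and all constants depend only on $d$. We test stationarity with vector fields built from the functions
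\[
u_\infty=\frac1x,\qquad u_\xi=\frac{|X-\xi|^2}{x}\quad(\xi\in\RR^n).
\]
Monotonicity formulas for these functions, taken one at a time, appear in \cite{Ng}. What we need in addition is an identity which involves two of them.

Each of these functions satisfies $\nabla^2u=ug$ and $|\nabla u|=u$. Define the \emph{tilt} of a plane $P$ relative to $\xi$ by $\tau_\xi=|(\nabla u_\xi)^\perp|/u_\xi$, and write $\tau=\tau_\infty$. Then
\begin{equation}\label{basic}
\dv_P\nabla(u_\xi^{-d})=-d(d+1)\,\tau_\xi^2\,u_\xi^{-d}.
\end{equation}
If $e$ is the Euclidean unit vertical vector, then in terms of Euclidean norms
\[
\tau=|e^\perp|,\qquad\tau_\xi=\Big|\frac{2x\,(X-\xi)^\perp}{|X-\xi|^2}-e^\perp\Big| .
\]
Consequently
\begin{equation}\label{radial}
|(X-\xi)^\perp|\le\frac{|X-\xi|^2}{2x}\,(\tau+\tau_\xi).
\end{equation}

\begin{lemma}\label{slab}
For $0<t\le r$,
\[
\|V\|\big(B^+(\xi,r)\cap\{t\le x\le2t\}\big)\le C\lambda\,(r/t)^d,\qquad
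\int_{B^+(\xi,r)}x^{d+1}\,dV\le C\lambda r^{d+1}.
\]
\end{lemma}
\begin{proof}
On the first set, $\cosh\dist(X,(r,\xi))=(r^2+|X-\xi|^2)/2rx\le r/t$. Since $v(R)\le C\cosh^dR$, this gives the first bound. The second follows by summing over $t=2^{-k}r$.
\end{proof}

Fix a smooth function $\chi$ which increases from $0$ on $[0,1]$ to $1$ on $[2,\infty)$, and set $\chi_t=\chi(x/t)$ and $\varphi_r=1-\chi(|X-\xi|/r)$. Their hyperbolic gradients satisfy $|\nabla\chi_t|\le C$ and $|\nabla\varphi_r|\le Cx/r$.

\begin{lemma}\label{tilt}
$\displaystyle\int_{B^+(\xi,r)}x^d\tau^2\,dV\le C\lambda r^d$.
\end{lemma}
\begin{proof}
Using the field $\varphi_r\chi_t\nabla x^d$ and \eqref{basic}, we obtain
\begin{equation}\label{flux}
d(d+1)\int\varphi_r\chi_t\,x^d\tau^2\,dV=\int\big\langle\nabla(\varphi_r\chi_t),(\nabla x^d)^\top\big\rangle\,dV .
\end{equation}
The right side is at most
\[
\frac Cr\int_{B^+(\xi,2r)}x^{d+1}\,dV+C\int_{B^+(\xi,2r)\cap\{t\le x\le2t\}}x^d\,dV\le C\lambda r^d
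\]
by Lemma \ref{slab}. Now let $t\to0$.
\end{proof}

The next lemma compares the two tilts. It uses the weight
\[
\sigma_\xi=(u_\infty u_\xi)^{-d}=\Big(\frac x{|X-\xi|}\Big)^{2d},
\]
which is comparable to $1$ on any vertical cone with vertex $\xi$.

\begin{lemma}\label{cone}
$\displaystyle\int_{B^+(\xi,r)}\sigma_\xi\tau_\xi^2\,dV\le\int_{B^+(\xi,2r)}\sigma_\xi\tau^2\,dV+C\lambda$.
\end{lemma}
\begin{proof}
Let $Z=u_\infty^{-d}\nabla u_\xi^{-d}-u_\xi^{-d}\nabla u_\infty^{-d}$. The cross terms in its divergence cancel, so by \eqref{basic},
\[
\dv_PZ=-d(d+1)\,\sigma_\xi(\tau_\xi^2-\tau^2),\qquad|Z|\le2d\,\sigma_\xi .
\]
Apply stationarity to $(\varphi_r-\varphi_s)\chi_tZ$, where $0<t<s<r/2$. The gradient of $\varphi_r-\varphi_s$ is bounded, and is supported in the two shells $\{\rho\le|X-\xi|\le2\rho\}$, $\rho=s,r$. On such a shell $\sigma_\xi\le C(x/\rho)^{d+1}$, because $2d\ge d+1$. By Lemma \ref{slab}, each shell therefore contributes at most $C\lambda$. The term containing $\nabla\chi_t$ is at most $C(t/s)^{2d}\lambda(r/t)^d$. Thus
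\[
\int(\varphi_r-\varphi_s)\chi_t\,\sigma_\xi\tau_\xi^2\,dV\le\int_{B^+(\xi,2r)}\sigma_\xi\tau^2\,dV+C\lambda+C\lambda\,t^dr^ds^{-2d}.
\]
Let $t\to0$ and then $s\to0$.
\end{proof}

\section{The key estimate: bounded entropy controls flatness at infinity}

We first explain how Theorem \ref{estimate} gives uniform rectifiability, and then prove it. The point of the proof is that a single $(d+1)$-plane which is nearly vertical, and nearly contains many points of $\RR^n$, forces those points to lie near a $d$-plane.

\subsection{Theorem \ref{estimate} implies uniform rectifiability}

By the theorem of David and Semmes \cite{DS1}, a $d$-regular set $E$ is uniformly rectifiable if and only if $\nu=\calH^d|_E$ satisfies
\[
\int_{B(\xi_0,R)}\int_0^R\beta_\nu(\xi,r)^2\,\frac{dr}r\,d\nu(\xi)\le C_ER^d\qquad(\xi_0\in E,\ 0<R<\diam E).
\]
Assume c) of Theorem \ref{main}. Applying Theorem \ref{estimate} in $\HH^{N+1}$ to a small multiple of $\nu$ gives exactly this inequality. The numbers $\beta_\nu$ are the same in $\RR^N$ as in $\RR^n$, since a best approximating plane can be taken in $\RR^n$. Hence c) implies a).

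\subsection{Proof of Theorem \ref{estimate}}

\begin{lemma}\label{linalg}
Let $B=B(\xi,r)$. For every $X\in\HH^{n+1}$ and every $(d+1)$-plane $P$ at $X$,
\[
r^{d+2}\beta_\nu(\xi,r)^2\le\int_B\big(|(X-\zeta)^\perp|^2+r^2\tau^2\big)\,d\nu(\zeta).
\]
\end{lemma}
\begin{proof}
We may assume $\nu(B)>0$. Let $\bar\zeta$ be the center of mass of $\nu|_B$. Let $m_1\ge\dots\ge m_n\ge0$ be the eigenvalues of $\int_B(\zeta-\bar\zeta)\otimes(\zeta-\bar\zeta)\,d\nu$, with orthonormal eigenvectors $e_i\in\RR^n$. Then $r^{d+2}\beta_\nu^2=\sum_{i>d}m_i$ and $m_{d+1}\le r^2\nu(B)$.

Set $t_i=|e_i^\top|^2\in[0,1]$. Since $e,e_1,\dots,e_n$ is an orthonormal basis of $\RR^{n+1}$, we have $\sum t_i=d+1-|e^\top|^2=d+\tau^2$. It follows that $\sum m_it_i\le m_1+\dots+m_d+\tau^2m_{d+1}$. Therefore
\[
\int_B|(X-\zeta)^\perp|^2\,d\nu\ge\int_B|(\bar\zeta-\zeta)^\perp|^2\,d\nu=\sum_im_i(1-t_i)\ge\sum_{i>d}m_i-\tau^2r^2\nu(B). \qedhere
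\]
\end{proof}

Suppose that $X\in\calB_K((r,\xi))$ and $\zeta\in B(\xi,r)$. Then
\begin{equation}\label{range}
e^{-K}r\le x\le|X-\zeta|<2e^Kr .
\end{equation}
Hence $\sigma_\zeta\ge e^{-CK}$ at $X$, and \eqref{radial} gives $|(X-\zeta)^\perp|\le2e^{3K}r(\tau+\tau_\zeta)$. Integrating Lemma \ref{linalg} with respect to $V$ over $\calB_K((r,\xi))$, we find
\[
\|V\|\big(\calB_K((r,\xi))\big)\beta_\nu(\xi,r)^2\le\frac{e^{CK}}{r^d}\int_{B(\xi,r)}\int_{\{e^{-K}r\le|X-\zeta|<2e^Kr\}}\sigma_\zeta(\tau^2+\tau_\zeta^2)\,dV\,d\nu(\zeta).
\]

Now integrate with respect to $d\nu(\xi)\,dr/r$ over $B(\xi_0,R)\times(0,R)$. For fixed $\zeta$ and $r$, the points $\xi$ which contribute have $\nu$-measure at most $r^d$. For fixed $\zeta$ and $X$, the radii allowed by \eqref{range} have $dr/r$-measure at most $2K+\log2$. So the left side of the inequality in Theorem \ref{estimate} is at most
\[
e^{CK}\int_{B(\xi_0,2R)}\int_{B^+(\zeta,2e^KR)}\sigma_\zeta(\tau^2+\tau_\zeta^2)\,dV\,d\nu(\zeta).
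\]
By Lemma \ref{cone} and Fubini's theorem, this is at most
\[
e^{CK}\Big(\lambda R^d+\int_{B^+(\xi_0,6e^KR)}\tau^2\Big(\int\sigma_\zeta\,d\nu(\zeta)\Big)\,dV\Big).
\]
Splitting $\RR^n$ into dyadic annuli about $y$, the growth bound on $\nu$ gives
\begin{equation}\label{poisson}
\int\sigma_\zeta\,d\nu(\zeta)=x^{2d}\int\frac{d\nu(\zeta)}{(x^2+|y-\zeta|^2)^d}\le Cx^d .
\end{equation}
Lemma \ref{tilt} now completes the proof. \hfill$\Box$

\section{Minimal submanifolds over uniformly rectifiable sets}

We next prove that a) implies b) in Theorem \ref{main}. The cone over $E$ is divided into regions, in each of which $E$ is close to a single Lipschitz graph. We close up each graph to a nearly round sphere and fill it with a minimal submanifold. To keep the total entropy finite, each sphere is pushed off $\RR^n$ wherever it no longer follows $E$. An extra dimension serves a similar purpose in the parametrizations of \cite{DS1}.

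\subsection{Filling a cycle}

For a compactly supported integral $d$-cycle $T$ in $\RR^N$ and $p=(x,y)\in\HH^{N+1}$, the visual volume is
\[
\vis(T,p)=\frac1{|S^d|}\int\Big(\frac{2x}{|p-\zeta|^2}\Big)^d\,d\|T\|(\zeta).
\]
This is the normalized mass of $T$ in the round metric seen from $p$. In particular it is at most $1$ if $T$ is a round sphere. Part i) of the next proposition is the bound of Gromov mentioned in the introduction; we include its proof.

\begin{proposition}\label{fill}
There is an area-minimizing integral $(d+1)$-current $Y$ in $\HH^{N+1}$, without boundary there, such that:
\begin{enumerate}
\item[i)] $\|Y\|(\calB_R(p))\le\vis(T,p)\,v(R)$ for all $p$ and $R$;
\item[ii)] if a round $(N-d-1)$-sphere $\Sigma\subset\RR^N$, with center $z$ and radius $r$, has nonzero linking number with $T$ and $\dist(\Sigma,\spt T)\ge cr>0$, then $\spt Y$ contains a point $X$ with $|X-z|=r$ and $x\ge cr/\sqrt2$.
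\end{enumerate}
\end{proposition}
\begin{proof}
Let $T_\e$ be the translate of $T$ to height $\e$, and let $Y_\e$ minimize hyperbolic mass with boundary $T_\e$. We can take $Y_\e$ supported in the hyperbolic convex hull of $\spt T_\e$, because projection onto a convex set does not increase mass.

Let $s=\dist(p,\cdot)$ and $h(s)=v(\min(s,R))/(|S^d|\sinh^ds)$. The field $Z=h(s)\nabla s$ satisfies
\[
\dv_PZ=(h'+dh\coth s)+(h\coth s-h')\,|(\nabla s)^\perp|^2 .
\]
The first term equals ${\bf 1}_{\{s<R\}}$. The second is nonnegative, because $(d+1)\cosh s\int_0^s\sinh^d\ge\sinh^{d+1}s$. The first variation of a minimizer is bounded by the mass measure of its boundary, so
\[
\|Y_\e\|(\calB_R(p))\le\frac{v(R)}{|S^d|}\int\big(\e\sinh\dist(p,(\e,\zeta))\big)^{-d}\,d\|T\|(\zeta).
\]
As $\e\to0$, the right side tends to $\vis(T,p)v(R)$. Hence a subsequence of the $Y_\e$ converges to a minimizing current $Y$ which satisfies i), and the supports converge on compact sets.

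For ii), let $H$ be the hemisphere of dimension $N-d$ with boundary $\Sigma$. Joining the cylinder $[0,\e]\times T$ to $Y_\e$ gives a chain with boundary $T$. Up to sign, its intersection number with $H$ is the linking number of $T$ and $\Sigma$. For small $\e$ the cylinder misses $H$, so there is a point $X\in H\cap\spt Y_\e$. The point $\zeta\in\Sigma$ nearest to $X$ satisfies $|X-\zeta|\le\sqrt2\,x$. On the other hand, the complement of $B^+(\zeta,cr)$ is convex and contains $\spt T_\e$, so it contains $X$. Thus $x\ge cr/\sqrt2$, and this persists in the limit.
\end{proof}

\noindent{\it Proof of Corollary \ref{link}:} Let $Y$ be the filling of $T$. By i) and \eqref{poisson}, $\lambda(Y)\le C\Lambda$. If $(\xi,r)\in G$, then by ii) there is a point of $\spt Y$ whose distance from $(r,\xi)$ has hyperbolic cosine at most $4/c$. So with $K=1+\log(8/c)$, the ball $\calB_K((r,\xi))$ has mass at least $v(1)$. Now apply Theorem \ref{estimate}. \hfill$\Box$

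\subsection{Construction of the submanifold}

Let $E$ be uniformly rectifiable. After adjoining a $d$-plane which meets $E$, we may assume that $E$ is unbounded. Fix a system of dyadic cubes $Q$ on $E$, with side lengths $\ell(Q)$, so that $\diam Q\simeq\ell(Q)$ and $\calH^d(Q)\simeq\ell(Q)^d$. We use the corona decomposition of \cite{DS1}, see also \cite[Ch.~I.3]{DS2}, with each bad cube counted as a family by itself. It states that for any $\delta>0$ the cubes can be partitioned into families $S$ with the following properties.
\begin{enumerate}
\item[(C1)] Each $S$ has a top cube $Q_S$ which contains all its members. If $Q\in S$ and $Q\subset Q'\subset Q_S$, then $Q'\in S$.
\item[(C2)] $\sum_{Q_S\subset Q}\ell(Q_S)^d\le C\ell(Q)^d$ for every cube $Q$.
\item[(C3)] For each $S$ there are a $d$-plane $P_S$ and a $\delta$-Lipschitz map $f_S:P_S\to P_S^\perp$ whose graph passes within $C\ell(Q)$ of each $Q\in S$.
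\end{enumerate}
The number $\delta$ will be chosen small in terms of $n$ and $d$. Constants denoted $C$ may depend on $\delta$ and $E$, while those denoted $C_d$ depend only on $d$.

\medskip

\noindent{\bf The spheres:} Fix $S$, and define $d_S(w)=\inf_{Q\in S}\,(\ell(Q)+\dist(w,Q))$ for $w\in\RR^n$. Use coordinates $(a,b,h)\in P_S\times P_S^\perp\times\RR=\RR^{n+1}$ in which some point of $Q_S$ has $a=0$. Set $L=4(\ell(Q_S)+\diam Q_S)$.

In the $(d+1)$-plane $\{b=0\}$, take the ball of radius $L/\delta$ which is centered on the positive $h$-axis and meets $\{h=0\}$ in the disc $\{|a|\le L\}$. Let $M$ be the boundary of the part of this ball lying in $\{h\ge0\}$. It consists of this flat disc and a spherical part, on which $|a|\ge L$ or $h\ge L$. Define
\[
\Psi(a,b,h)=\big(a,\ b+f_S(a),\ h+\delta\,d_S(a,f_S(a))\big),\qquad\Gamma_S=\Psi(M).
\]
Then $\Gamma_S$ lies within $C\ell(Q_S)$ of $Q_S$, and
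\begin{equation}\label{lift}
d_S(w)\le h/\delta\quad\text{for all }(w,h)\in\Gamma_S\subset\RR^n\times\RR .
\end{equation}

The map $\Psi$ is $(1+C_d\delta)$-bi-Lipschitz, and a map of $\RR^{n+1}$ of the same kind carries the round sphere to $M$. So $\Gamma_S=F(\Sigma_0)$, where $\Sigma_0$ is round and $F$ is a $(1+C_d\delta)$-bi-Lipschitz homeomorphism of $\RR^{n+1}$. Changing variables,
\[
\vis(\Gamma_S,(x,y))\le(1+C_d\delta)\vis(\Sigma_0,(x,F^{-1}y))\le1+C_d\delta .
\]
Let $Y_S\subset\HH^{n+2}$ be the filling of $\Gamma_S$ given by Proposition \ref{fill}. All its density ratios are at most $1+C_d\delta$. By Allard's theorem \cite{Al}, if $\delta$ is small enough in terms of $n$ and $d$, then $Y_S$ is a smooth, properly embedded submanifold of multiplicity one, with second fundamental form bounded independently of $S$. We let $Y$ be the disjoint union of the $Y_S$.

\medskip

\noindent{\bf Bounding the entropy:} We claim that for every ball $B=B((w_0,h_0),r)$ in $\RR^{n+1}$,
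\begin{equation}\label{upper}
\sum_S\calH^d(\Gamma_S\cap B)\le Cr^d .
\end{equation}
Each term is at most $C\min(r,\ell(Q_S))^d$. Consider the families with $\Gamma_S\cap B\neq\emptyset$. If $\ell(Q_S)\le r$, then $Q_S\subset B(w_0,Cr)$, so these families contribute at most $Cr^d$ by (C2).

Suppose instead that $\ell(Q_S)>r$, and set $s=r+|h_0|$. Choose $(w,h)\in\Gamma_S\cap B$. Then $h\le s\le h+2r\le C\ell(Q_S)$. By \eqref{lift}, $S$ contains a cube $Q$ with $\ell(Q)+\dist(w_0,Q)\le Cs$. By (C1), we may replace $Q$ with an ancestor in $S$ and so assume also that $\ell(Q)\ge s/C$. There are only boundedly many such cubes, and each belongs to one family. This proves \eqref{upper}.

From \eqref{upper} and \eqref{poisson} we get $\sum_S\vis(\Gamma_S,p)\le C$ for all $p$. Hence $\lambda(Y)\le C$. Each $Y_S$ which meets $\calB_R(p)$ has area at least $v(1)$ in $\calB_{R+1}(p)$, so the union is locally finite and $Y$ is properly immersed.

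\medskip

\noindent{\bf Following the cone:} Let $(t,\xi)\in\widehat E$. Choose a cube $Q\ni\xi$ with $r:=\ell(Q)\simeq t$, and let $S$ be its family. Let $a_0$ be the $a$-coordinate of $\xi$, so that $|a_0|\le L/4$ and $r\le L/4$. By (C3), the point $z=\Psi(a_0,0,0)$ lies within $Cr$ of $\xi$.

Consider the sphere of radius $r$ about $(a_0,0,0)$ in the plane $\{a=a_0\}$. It has distance at least $r$ from $M$. The ball it bounds meets $M$ once, transversally, at its center, so it links $M$. Since $\Psi$ acts on this plane as a translation, the image of this sphere is a round sphere of radius $r$ about $z$. It links $\Gamma_S$ and has distance at least $r/2$ from it. By Proposition \ref{fill} ii), $Y_S$ contains a point $X$ with $|X-z|=r$ and $x\ge r/3$. This point is within bounded distance of $(t,\xi)$, which completes the proof of Theorem \ref{main}. \hfill$\Box$

\section{Curvature and BMO domains}

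We now prove Theorem \ref{curves}. Both parts are reduced to statements about sequences indexed by dyadic intervals. In one direction we estimate the curvature of $Y$ by the thickness of the convex hull of $\Gamma$, following Seppi \cite{Sep} and Bishop \cite{Bi1}. In the other we use the tangent planes of $Y$ to build a pseudoanalytic extension of $f$, in the sense of Dyn'kin \cite{Dy}. This extension need not be injective, which is why the topology of $Y$ plays no role.

\subsection{Reduction to dyadic intervals}

Constants may now depend on $\Gamma$. The map $f$ extends to a quasisymmetric homeomorphism of $\CC$, and we use this fact and the Koebe distortion theorem freely \cite{Po}. For an interval $I\subset\RR$ with midpoint $t_I$, set
\[
\ell(I)=\diam f(I),\quad\xi_I=f(t_I),\quad p_I=(\ell(I),\xi_I),\quad z_I=t_I+i|I|,\quad T(I)=I\times[\tfrac12|I|,|I|].
\]
Then $|f'|\simeq\ell(I)/|I|$ on $T(I)$, and there is an $\alpha\in(0,1)$ such that
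\begin{equation}\label{holder}
(|J|/|I|)^{2-\alpha}\lesssim\ell(J)/\ell(I)\lesssim(|J|/|I|)^\alpha\qquad(J\subset I).
\end{equation}
The upper bound holds for any quasisymmetric map of the plane. The lower bound follows from the Ahlfors distortion theorem, because each circle centered on $\Gamma$ meets $\Omega^*$ in a set of definite angular measure; see also \cite[Ch.~5]{Po}. From now on $I$ and $J$ are dyadic. The sets $f(T(J))$ have disjoint interiors and area comparable to $\ell(J)^2$, so
\begin{equation}\label{area}
\sum_{J\subset I}\ell(J)^2\lesssim\ell(I)^2 .
\end{equation}

The surface $Y$ lies in the convex hull of $\Gamma$, which is the complement of the half-balls over discs missing $\Gamma$. In particular $\dist(y,\Gamma)\le x$ on $Y$. Moreover, $\Omega$ and $\Omega^*$ each contain a disc of radius comparable to $\ell(I)$ within distance $C\ell(I)$ of $\xi_I$, and $Y$ separates the half-balls over them. Thus for some $R_0$, the balls $\calB_{R_0}(p_I)$ cover $Y$, and each contains a point $q_I\in Y$. For any fixed $R$, the balls $\calB_R(p_I)$ have bounded overlap.

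As for any minimizing boundary in a hyperbolic three-manifold of infinite injectivity radius, $|A|$ and the area of $Y$ in unit balls are uniformly bounded. Sequences of such surfaces subconverge smoothly, with multiplicity one. Define
\[
a_R(I)^2=\int_{Y\cap\calB_R(p_I)}|A|^2\,d\mu .
\]
By Simons' equation and the mean value inequality, $|A|\lesssim a_{R+1}(I)$ on $Y\cap\calB_R(p_I)$.

Call a nonnegative sequence $(c_I)$ \emph{Carleson} if $\sum_{J\subset I}c_J^2|J|\le C|I|$ for all $I$. Such a sequence is bounded. On $Y\cap\calB_R(p_I)$ we have $\omega(B(y,2x))\simeq|I|$. Hence \eqref{carlomega} implies that $a_R$ is Carleson for every $R$, and \eqref{carlomega} holds if $a_{R_0}$ is Carleson. By the mean value inequality, $\Omega$ is a BMO domain if and only if the sequence
\[
b_I=\max_{z\in T(I)}\ \im z\,|f''(z)/f'(z)|
\]
is Carleson.

We need two lemmas. The first is a standard almost diagonal estimate, cf.\ \cite{FJ}. Let $D(I,J)=|I|+|J|+\dist(I,J)$ and
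\[
k(I,J)=|I|^\alpha|J|^{1+\alpha}D(I,J)^{-1-2\alpha}.
\]

\begin{lemma}\label{schur}
If $(c_J)$ is Carleson, then so is $I\mapsto\sum_Jk(I,J)c_J$.
\end{lemma}
\begin{proof}
Summing over dyadic ranges of $D$ gives $\sum_{J:\,D(I,J)\ge s}k(I,J)\lesssim(|I|/s)^\alpha$ for $s\ge|I|$. In particular $\sum_Jk(I,J)\lesssim1$. Since $|I|k(I,J)=|J|k(J,I)$, also $\sum_I|I|k(I,J)\lesssim|J|$.

Fix $I_0$. By Cauchy--Schwarz and these two bounds, the terms with $J\subset3I_0$ contribute at most $C\sum_{J\subset3I_0}c_J^2|J|\lesssim|I_0|$ to the Carleson sum over $I\subset I_0$. For the other terms $D(I,J)\ge|I_0|$, so they contribute at most $C\sum_{I\subset I_0}(|I|/|I_0|)^{2\alpha}|I|\lesssim|I_0|$.
\end{proof}

The second is proved by the blow-up argument at infinity used in \cite[\S2]{AM2}.

\begin{lemma}\label{sheet}
Given $R_1$ and $\delta>0$, there exist $R_2\ge R_1+3$ and $\e>0$ with the following property. If $a_{R_2}(I)<\e$, then $Y\cap\calB_{R_1}(p_I)$ lies in a single piece of $Y$ which is a graph, of $\mathcal C^1$ norm at most $\delta$, over the disc of radius $R_1+1$ about $p_I$ in a vertical half-plane.
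\end{lemma}
\begin{proof}
If not, there are intervals $I_j$ with $a_j(I_j)\to0$ for which the conclusion fails. Apply similarities which carry $p_{I_j}$ to $(1,0)$. Along a subsequence, the curves converge to a quasicircle $\Gamma_*$ through $0$ and $\infty$. The surfaces converge smoothly, with multiplicity one, to a surface $Y_*$ which spans $\Gamma_*$ and is totally geodesic. A component of $Y_*$ is a plane in the convex hull of $\Gamma_*$, so its boundary circle lies in $\Gamma_*$. Thus $\Gamma_*$ is a line through $0$, and $Y_*$ is the vertical half-plane over it. This is a contradiction.
\end{proof}

Once $R_1$ and a small $\delta$ have been chosen, we call $I$ \emph{good} if $a_{R_2}(I)<\e$. In that case, any two points of $Y\cap\calB_{R_1}(p_I)$ are joined in $Y$ by a path of length at most $C(R_1)$, along which $|A|\lesssim a_{R_2}(I)$.

\subsection{The BMO condition controls the curvature}

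Assume that $(b_I)$ is Carleson, and let $F_I(z)=f(z_I)+f'(z_I)(z-z_I)$. If $J$ is a child of $I$, the segment from $z_I$ to $z_J$ lies in $T(I)$. Integrating $f''$ along it gives
\begin{equation}\label{step}
\Big|\log\frac{f'(z_J)}{f'(z_I)}\Big|\le2b_I,\qquad|F_I-F_J|\lesssim b_I\,\ell(I)\quad\text{on }3I .
\end{equation}
The second estimate also holds for a neighbor $J$ of the same length, with $b_I+b_J$ in place of $b_I$.

\medskip

\noindent{\bf Approximation at one scale:} Let $t\in I$, and follow the decreasing chain of intervals $J\subset I$ which contain $t$. Stop at the first $J_0$, if there is one, for which $b_{J_0}>1/30$. Always $|f(t)-F_J(t)|\lesssim\ell(J)$, and for $J=J_0$ this is at most $Cb_{J_0}\ell(J_0)$. So by \eqref{step},
\[
|f(t)-F_I(t)|\lesssim\sum_{J\ \rm in\ the\ chain}b_J\,\ell(J).
\]
For every $J$ in the chain, including $J_0$, the first part of \eqref{step} gives $|f'(z_J)|\le(|I|/|J|)^{1/8}|f'(z_I)|$. Thus $\ell(J)\lesssim(|J|/|I|)^{7/8}\ell(I)$. By Cauchy--Schwarz,
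\[
|f(t)-F_I(t)|\lesssim c_I\,\ell(I),\qquad c_I^2:=\sum_{J\subset I}b_J^2\,(|J|/|I|)^{3/2}.
\]
Interchanging sums shows that $(c_I)$ is Carleson. So is the sum $c_I^*$ of $c_J$ over $I$ and its two neighbors. We conclude that $|f-F_I|\lesssim c_I^*\ell(I)$ on $3I$.

\medskip

\noindent{\bf Trapping the convex hull:} Let $s_I$ be the signed distance to the oriented line $F_I(\RR)$. Given $t\in\RR$, let $I'\supset I$ be the smallest dyadic interval with $t\in3I'$. Then $\ell(I')\simeq\ell(I)+|f(t)-\xi_I|$ and $|s_{I'}(f(t))|\lesssim c^*_{I'}\ell(I')$.

Suppose that $I\subset J\subsetneq I'$, and that $J^+$ is the parent of $J$. By \eqref{step}, the directions of the lines of $J$ and $J^+$ differ by at most $2b_{J^+}$. These lines pass through $F_J(t_I)$ and $F_{J^+}(t_I)$, which are within $Cb_{J^+}\ell(J^+)$ of each other and within $C\ell(I')$ of $f(t)$. Hence $|s_J-s_{J^+}|\lesssim b_{J^+}\ell(I')$ at $f(t)$. Summing over $J$ and using \eqref{holder}, we get
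\[
|s_I(f(t))|\lesssim\ell(I')\sum_{I\subset J\subset I'}c_J^*\lesssim\gamma_I\,\frac{\ell(I')^2}{\ell(I)},\qquad\gamma_I:=\sum_{J\supset I}c_J^*\,(|I|/|J|)^\alpha .
\]
The sequence $(\gamma_I)$ is Carleson by Lemma \ref{schur}. We have shown that the inequality
\begin{equation}\label{trap}
|s_I(y)|\le C\gamma_I\,\frac{\ell(I)^2+|X-\xi_I|^2}{\ell(I)}
\end{equation}
holds for $X=(0,y)\in\Gamma$. The set where \eqref{trap} fails consists of at most two half-balls (or vertical half-spaces, if $\gamma_I=0$), and their bases miss $\Gamma$. Therefore \eqref{trap} holds on $Y$.

\medskip

\noindent{\bf The curvature:} The function $h=s_I(y)/x$ satisfies $\nabla^2h=hg$ and $|\nabla h|^2=1+h^2$ on $\HH^3$. If $\bf n$ is the unit normal of $Y$, then
\[
\nabla_Y^2h=hg+(\del_{\bf n}h)A,\qquad\Delta_Yh=2h .
\]
By \eqref{trap}, $|h|\lesssim\gamma_I$ on $Y\cap\calB_{R_0+1}(p_I)$. Interior estimates give the same bound for $\nabla_Yh$ and $\nabla_Y^2h$ on $Y\cap\calB_{R_0}(p_I)$. If $\gamma_I$ is small, then $|\del_{\bf n}h|\ge1/2$ there, and so $|A|\lesssim\gamma_I$. If not, the same bound holds because $|A|$ is bounded. Thus $a_{R_0}(I)\lesssim\gamma_I$, which proves \eqref{carlomega}.

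\subsection{The curvature controls the conformal map}

Assume \eqref{carlomega}. Let $T^*(I)$ be the concentric enlargement of $T(I)$ by the factor $11/10$, and write $J\sim I$ if $T^*(I)$ meets $T^*(J)$. Choose a smooth partition of unity $\psi_I$ on the lower half-plane, subordinate to the mirror images of the $T^*(I)$, with $|\nabla\psi_I|\lesssim1/|I|$. The set $f(T^*(I))$ lies in a disc $D_I=B(\xi_I,C\ell(I))$.

Let $\rho_I$ be the reflection in the circle at infinity of the totally geodesic plane tangent to $Y$ at $q_I$. Choose $R_1$ so that $q_J\in\calB_{R_1}(p_I)$ whenever $J\sim I$. If $\delta$ is small and $I$ is good, then the tangent planes along the graph in Lemma \ref{sheet} are close to a vertical half-plane through $p_I$. The corresponding reflections are then close, on $D_I$, to the reflection in a line through $\xi_I$. They depend smoothly on the plane, and the tangent plane varies along $Y$ with speed at most $C|A|$. Hence, if $I$ is good and $J\sim I$,
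\begin{equation}\label{reflect}
|\rho_J-\xi_I|\lesssim\ell(I),\qquad|\rho_J-\rho_I|\lesssim a_{R_2}(I)\,\ell(I)\qquad\text{on }D_I .
\end{equation}

Define $g_I(z)=\rho_I(f(\bar z))$ if $I$ is good, and $g_I=\xi_I$ otherwise. In both cases $g_I$ is holomorphic on the mirror image of $T^*(I)$, and $|g_I-\xi_I|\lesssim\ell(I)$ there. Let $\Phi=f$ on the closed upper half-plane and $\Phi=\sum\psi_Ig_I$ on the lower half-plane. Then $\Phi$ is continuous on $\CC$, and $|\Phi(w)|=O(|w|^{2-\alpha})$ at infinity by \eqref{holder}. We claim that on the mirror image of $T(I)$,
\begin{equation}\label{dbar}
|\bar\del\Phi|=\Big|\sum_{J\sim I}(g_J-g_I)\,\bar\del\psi_J\Big|\lesssim a_{R_3}(I)\,\frac{\ell(I)}{|I|},\qquad R_3=R_1+R_0+R_2 .
\end{equation}
If every $J\sim I$ is good, this follows from \eqref{reflect}. Otherwise $a_{R_3}(I)\ge\e$, and the bound $|g_J-g_I|\lesssim\ell(I)$ suffices.

By \eqref{dbar} and \eqref{holder}, $\bar\del\Phi$ is locally integrable up to $\RR$. Apply the Cauchy--Pompeiu formula on the two halves of a large disc. The terms on $\RR$ cancel because $\Phi$ is continuous. After two differentiations, the term on the circle tends to zero as its radius grows. Thus
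\[
f''(z)=-\frac2\pi\int_{\im w<0}\frac{\bar\del\Phi(w)}{(w-z)^3}\,|dw|^2\qquad(\im z>0).
\]
For $z\in T(I)$ and $\bar w\in T(J)$ we have $|w-z|\simeq D:=D(I,J)$. Comparing $I$ and $J$ with an interval of length $D$ which contains both, \eqref{holder} gives $\ell(J)/\ell(I)\lesssim(|J|/D)^\alpha(D/|I|)^{2-\alpha}$. Therefore
\[
b_I\lesssim\frac{|I|^2}{\ell(I)}\sum_Ja_{R_3}(J)\,\frac{\ell(J)\,|J|}{D(I,J)^3}\lesssim\sum_Jk(I,J)\,a_{R_3}(J).
\]
By Lemma \ref{schur}, $(b_I)$ is Carleson. This finishes the proof of Theorem \ref{curves} i).

\subsection{Chord-arc curves}

We show that each of the three conditions in Theorem \ref{curves} ii) is equivalent to
\begin{equation}\label{slabY}
\mu\big(Y\cap B^+(\xi,r)\cap\{t\le x\le2t\}\big)\le Cr/t\qquad(\xi\in\Gamma,\ 0<t\le r).
\end{equation}

\noindent{\bf Length:} If $\Gamma$ is chord-arc, then $B(\xi,Cr)$ contains at most $C'r/t$ arcs $f(J)$ with $\ell(J)\simeq t$. Indeed, these arcs have bounded overlap, and each has length at least $\ell(J)$. This gives \eqref{slabY}.

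Conversely, assume \eqref{slabY}. Partition $I$ into the maximal intervals $J$ with $\ell(J)\le t$. The balls $\calB_{R_0+1}(p_J)$ have bounded overlap, and each contains area at least $v(1)$ of $Y$. So there are at most $C\ell(I)/t$ such intervals, and the inscribed polygon which they determine has length at most $C\ell(I)$. Letting $t\to0$ gives the same bound for the length of $f(I)$. By quasisymmetry, $\Gamma$ is chord-arc.

\medskip

\noindent{\bf Entropy:} Finite entropy implies \eqref{slabY} by Lemma \ref{slab}. For the converse, normalize $p=(1,0)$ and let $R\ge1$. On $\calB_R(p)$ we have $e^{-R}<x<e^R$ and $|X|^2\le2xe^R$. By \eqref{slabY}, the part of $Y\cap\calB_R(p)$ in $\{t\le x\le2t\}$ has area at most $C(e^R/t)^{1/2}$. Summing over dyadic $t$ gives $Ce^R$. Radii $R<1$ are handled by monotonicity.

\medskip

\noindent{\bf Curvature:} Let $w=\del_{\bf n}u_\infty$, so that $|w|=\tau/x$. From $\nabla^2u_\infty=u_\infty g$ and the Codazzi equation,
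\begin{equation}\label{weq}
\nabla_Yw=-A(\nabla_Yu_\infty),\qquad\Delta_Yw=-|A|^2w .
\end{equation}
Since $A$ is trace-free, $|\nabla_Yw|^2=\frac12|A|^2(1-\tau^2)x^{-2}$. Since $|A|$ is bounded, Caccioppoli's inequality for $w$ now gives
\[
\int_{Y\cap\calB_1(q)}|A|^2\,d\mu\lesssim\int_{Y\cap\calB_2(q)}\tau^2\,d\mu\qquad(q\in Y).
\]
Together with Lemma \ref{tilt}, this shows that finite entropy implies \eqref{carllength}.

Finally, assume \eqref{carllength}. Then $\sum_{J\subset I}a_R(J)^2\ell(J)\lesssim\ell(I)$ for each fixed $R$. Let $\tau_J$ be the supremum of $\tau$ on $Y\cap\calB_{R_0}(p_J)$. Fix an integer $m$, let $J'$ be the $m$th ancestor of $J$, and choose $R_1=R_1(m)\ge R_0$ so that $q_{J'}\in\calB_{R_1}(p_J)$. If $J$ is good, integrating the first equation of \eqref{weq} along a path from $q_{J'}$ gives
\[
\tau_J\le C\,\frac{\ell(J)}{\ell(J')}\,\tau_{J'}+C_m\,a_{R_2}(J),
\]
where $C$ is independent of $m$. If $J$ is not good, this holds trivially because $\tau\le1$.

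By \eqref{holder} and \eqref{area}, the sum of $\ell(J)^3$ over the $m$th generation descendants of $J'$ is at most $C2^{-\alpha m}\ell(J')^3$. Let $E_j$ be the sum of $\tau_J^2\ell(J)$ over the first $j$ generations in $I$. It follows that
\[
E_j\le C2^{-\alpha m}E_j+C_m\ell(I).
\]
Choosing $m$ large and letting $j\to\infty$, we conclude that $\int_{Y\cap B^+(\xi,2r)}x\tau^2\,d\mu\lesssim r$.

Now use \eqref{flux} with $d=1$, taking $\chi_t$ linear in $x$ on $[t,2t]$. On that range $\langle\nabla\chi_t,(\nabla x)^\top\rangle\ge x(1-\tau^2)$. Hence
\[
\int_{Y\cap B^+(\xi,r)\cap\{t\le x\le2t\}}x\,d\mu\le3\int_{Y\cap B^+(\xi,2r)}x\tau^2\,d\mu+\frac Cr\int_{Y\cap B^+(\xi,2r)}x^2\,d\mu .
\]
The last integral is at most $Cr^2$ by \eqref{area}. This gives \eqref{slabY}, and Theorem \ref{curves} is proved. \hfill$\Box$

\section{Examples}

We conclude by checking that both requirements in Theorem \ref{main} b) are needed. Let $E\subset\RR^n$ be any compact $d$-regular set, for instance the four-corner Cantor set, scaled so that its dyadic cubes have $\ell(Q)\le1$. For each cube $Q$, choose $\xi_Q\in Q$ and a round $d$-sphere $\Sigma_Q\subset\RR^n\times\RR$ with center $(\xi_Q,2\ell(Q))$ and radius $r_Q\le\ell(Q)$. The totally geodesic hemispheres spanning the $\Sigma_Q$ form a properly immersed minimal submanifold $Y\subset\HH^{n+2}$.

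If $r_Q=\ell(Q)$, then $\widehat E$ lies within bounded distance of $Y$. So the entropy bound cannot be omitted.

If $r_Q=\ell(Q)^2$, then $\sum_{Q\subset Q_0}r_Q^d\lesssim\ell(Q_0)^d$, and a ball of radius $r$ meets only boundedly many $\Sigma_Q$ with $\ell(Q)>r$. Thus the spheres satisfy \eqref{upper}, and $Y$ has finite entropy. Every point of $E$ is in the closure of $Y$. So it is not enough to require that $E$ lie in the boundary at infinity: the submanifold must stay near $\widehat E$ at all scales.

\begin{thebibliography}{DMSST}
\bibitem[AM1]{AM1} S.~Alexakis and R.~Mazzeo, Renormalized area and properly embedded minimal surfaces in hyperbolic 3-manifolds, Comm. Math. Phys. 297 (2010).
\bibitem[AM2]{AM2} S.~Alexakis and R.~Mazzeo, Complete Willmore surfaces in $\HH^3$ with bounded energy: boundary regularity and bubbling, J. Differential Geom. 101 (2015).
\bibitem[Al]{Al} W.~K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).
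\bibitem[An]{An} M.~T. Anderson, Complete minimal varieties in hyperbolic space, Invent. Math. 69 (1982).
\bibitem[AZ]{AZ} K.~Astala and M.~Zinsmeister, Teichm\"uller spaces and BMOA, Math. Ann. 289 (1991).
\bibitem[Be]{Be} J.~Bernstein, Colding Minicozzi entropy in hyperbolic space, arXiv:2007.10218.
\bibitem[BK]{BK} J.~Bernstein and D.~Ketover, Willmore energy and minimal fillings, arXiv:2610.26331.
\bibitem[Bi1]{Bi1} C.~J. Bishop, Weil--Petersson curves, $\beta$-numbers, and minimal surfaces, Ann. of Math. 202 (2025).
\bibitem[Bi2]{Bi2} C.~J. Bishop, Weil--Petersson curves, conformal energies, $\beta$-numbers, and minimal surfaces, preprint (long version of \cite{Bi1}).
\bibitem[BJ]{BJ} C.~J. Bishop and P.~W. Jones, Harmonic measure, $L^2$ estimates and the Schwarzian derivative, J. Anal. Math. 62 (1994).
\bibitem[Da]{Da} G.~David, Morceaux de graphes lipschitziens et int\'egrales singuli\`eres sur une surface, Rev. Mat. Iberoamericana 4 (1988).
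\bibitem[DM]{DM} G.~David and S.~Mayboroda, Approximation of Green functions and domains with uniformly rectifiable boundaries of all dimensions, arXiv:2010.09793.
\bibitem[DS1]{DS1} G.~David and S.~Semmes, Singular integrals and rectifiable sets in $\RR^n$, Ast\'erisque 193 (1991).
\bibitem[DS2]{DS2} G.~David and S.~Semmes, Analysis of and on uniformly rectifiable sets, Amer. Math. Soc., 1993.
\bibitem[DMSST]{DMSST} F.~Diaf, A.~Moriani, R.~Sma\"{\i}, G.~A. Smith and E.~Trebeschi, Weil--Petersson homeomorphisms, minimal lagrangian diffeomorphisms, and maximal surfaces in anti-de Sitter space, arXiv:2604.17804.
\bibitem[Dy]{Dy} E.~Dyn'kin, Estimates for asymptotically conformal mappings, Ann. Acad. Sci. Fenn. Math. 22 (1997).
\bibitem[FJ]{FJ} M.~Frazier and B.~Jawerth, A discrete transform and decompositions of distribution spaces, J. Funct. Anal. 93 (1990).
\bibitem[Gr]{Gr} M.~Gromov, Filling Riemannian manifolds, J. Differential Geom. 18 (1983).
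\bibitem[HL]{HL} R.~Hardt and F.-H. Lin, Regularity at infinity for area-minimizing hypersurfaces in hyperbolic space, Invent. Math. 88 (1987).
\bibitem[JX]{JX} X.~Jiang and J.~Xie, Asymptotics of high-codimensional area-minimizing currents in hyperbolic space, arXiv:2601.04027.
\bibitem[Li]{Li} F.-H. Lin, Asymptotic behavior of area-minimizing currents in hyperbolic space, Comm. Pure Appl. Math. 42 (1989).
\bibitem[Ma]{Ma} D.~Martino, Comparison between renormalized volume and area in the Weil--Petersson topology, arXiv:2609.03723.
\bibitem[NV]{NV} A.~Naber and D.~Valtorta, The singular structure and regularity of stationary varifolds, J. Eur. Math. Soc. 22 (2020).
\bibitem[Ng]{Ng} M.~T. Nguyen, Weighted monotonicity theorems and applications to minimal surfaces in $\HH^n$ and $S^n$, arXiv:2105.12625.
\bibitem[OA]{OA} OpenAI, Riesz transforms and uniform rectifiability in higher codimension, preprint, September 2026.
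\bibitem[Po]{Po} Ch.~Pommerenke, Boundary behaviour of conformal maps, Springer, 1992.
\bibitem[Sem]{Sem} S.~Semmes, A criterion for the boundedness of singular integrals on hypersurfaces, Trans. Amer. Math. Soc. 311 (1989).
\bibitem[Sep]{Sep} A.~Seppi, Minimal discs in hyperbolic space bounded by a quasicircle at infinity, arXiv:1411.3412.
\bibitem[Si]{Si} L.~Simon, Lectures on geometric measure theory, Australian National University, 1983.
\end{thebibliography}

\end{document}
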